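# The exact lower tail of the cover time of the two-dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_N$ be the cover time of $(\mathbb Z/N\mathbb Z)^2$ by simple random walk. We find the exact asymptotics of $\log\mathbb P(T_N\le t)$ throughout the lower tail, from barely superlinear times up to the window of typical fluctuations. In particular, there is a constant $c_*$ such that for every $\gamma\in(0,1)$,
$$-\log\mathbb P\Big(T_N\le \tfrac4\pi\gamma N^2\log^2N\Big)\sim c_*\,\frac{N^{2(1-\sqrt\gamma)}}{\gamma^{1/4}\sqrt{\log N}}.$$
The main step is a locality theorem for the Laplace transform of $T_N$, proved by comparison with a reflection positive loop soup. Combined with Zhou's recent limit law, it gives the result and identifies $c_*$ through a small-ball constant of critical Gaussian multiplicative chaos.

## 1. Introduction

Let $T_N$ be the cover time of $\mathbb T_N=(\mathbb Z/N\mathbb Z)^2$ by discrete-time simple random walk. Put
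$$g_x=\tfrac2\pi x^2\log x,\qquad Y_N=T_N/g_N-2\log N+\log\log N .$$

### Previous results

Dembo, Peres, Rosen and Zeitouni [DPRZ] proved that $T_N\sim\frac4\pi N^2\log^2N$ in probability. Following the Brownian result of Belius and Kistler [BK], Abe [A] proved that for some $a\in(0,1)$,
$$\mathbb P\big(|Y_N|\le(\log\log N)^a\big)\to1. \tag{1.1}$$
A recent preprint of Zhou [Z] proves that
$$Y_N\Rightarrow Y,\qquad \mathbb P(Y\le y)=\mathbb E\exp(-\kappa Ze^{-y}). \tag{1.2}$$
Here $\kappa>0$ is a constant, and $Z\in(0,\infty)$ is the total mass of the critical multiplicative chaos of the zero-average Gaussian free field on the unit torus. Analogous limit laws hold for wired domains [LS] and for Brownian motion [DRZ].

For the lower tail, the best result I know of is due to Comets, Gallesco, Popov and Vachkovskaia [CGPV]:
$$\mathbb P\big(T_N\le\tfrac4\pi\gamma N^2\log^2N\big)=\exp\big(-N^{2(1-\sqrt\gamma)+o(1)}\big),\qquad\gamma\in(0,1).$$
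Li, Shi and Xu [LSX] obtained sharp asymptotics in dimension $d\ge3$ for $\gamma>\frac{d+2}{2d}$, and list sharp asymptotics in dimension two as an open problem. Covering in linear time is exponentially unlikely [BGM].

### New results

**Theorem 1.** There is $c_*\in(0,\infty)$ with the following property. Let
$$V(N,s)=\sqrt2\,N^2(\pi s)^{-1/4}e^{-\sqrt{\pi s}}.$$
Whenever $s\to\infty$ and $V(N,s)\to\infty$,
$$-\log\mathbb P(T_N\le sN^2)=(c_*+o(1))\,V(N,s).$$

Taking $s=\frac4\pi\gamma\log^2N$ gives the formula in the abstract. The condition $V(N,s)\to\infty$ says only that the probability tends to zero, so all moderate deviations are included. Also, $s$ may diverge arbitrarily slowly. The exponential rate for covering in linear time $sN^2$ is therefore asymptotic to $\sqrt2c_*(\pi s)^{-1/4}e^{-\sqrt{\pi s}}$ for large $s$.

I do not have a closed form for $c_*$. It is characterized by either of the following relations.

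**Corollary 2.** As $x\to\infty$ and $\varepsilon\downarrow0$,
$$-\log\mathbb P(Y\le-x)\sim c_*e^{x/2},\qquad-\log\mathbb P(Z\le\varepsilon)\sim\frac{c_*^2}{4\kappa\varepsilon}.$$

For earlier small-deviation bounds for the chaos of zero-average fields, see [BOW].

Theorem 1 and Corollary 2 use the preprint [Z], and only through (1.2). The logarithmic correction can be obtained without it.

**Theorem 3** (independent of [Z]). For $\gamma\in(0,1)$,
$$-\log\mathbb P\big(T_N\le\tfrac4\pi\gamma N^2\log^2N\big)=N^{2(1-\sqrt\gamma)}(\log N)^{-1/2+o(1)}.$$

To treat both inputs together, let either $\omega_x=(\log\log x)^a$ or $\omega_x\equiv0$. By (1.1) or (1.2), respectively,
$$\lim_{A\to\infty}\limsup_{N\to\infty}\mathbb P(|Y_N|>\omega_N+A)=0. \tag{1.3}$$
For a large real number $L$, define
$$\ell=\log L,\qquad\lambda=\lambda_L=1/g_L,\qquad s_L=\tfrac2\pi\ell\,(2\ell-\log\ell-\omega_L),\qquad\bar\omega=1+\omega_L,$$
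$$\Psi(L,N)=\mathbb E\,e^{-\lambda(T_N-s_LN^2)},\qquad\psi(L,N)=(L/N)^2\log\Psi(L,N).$$

**Theorem 4 (locality).** There is an absolute constant $C_0$ such that for each $K\ge2$ there are $C_K,L_K$ with the following property. For $L\ge L_K$ and $N'\ge N\ge12KL$,
$$|\psi(L,N)|\le C_K\bar\omega,\qquad|\psi(L,N)-\psi(L,N')|\le C_0K^{-2}+C_K\bar\omega\,(L/N)^{1/3}.$$

Large deviations on arbitrarily large tori are thus determined by fluctuations on a torus whose size is comparable to $L$.

### Method

We replace the walk by a loop soup of intensity $1/2$. We divide the torus into cells and require each cell to be covered by loops that leave it. This model has symmetric transfer matrices, so its free energy is controlled from both sides by tori with boundedly many cells (Sections 3–5).

To return to the walk (Section 6), we use a chessboard estimate to show that the vertices missed by large loops are cheap to cover. We then attach all large loops to a single trajectory by undoing a loop erasure.

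Several tools are borrowed:

- the wire representation of loop soups [W, BU] and its reflection positivity [LT];
- chessboard estimates [FILS];
- the transfer-matrix bounds of Calkin and Wilf [CW];
- Matthews' random ordering [M].

**Conventions.** $C_0$ denotes absolute constants. The constants $c,C$ may depend on fixed parameters such as $K$, but never on $L$ or on the number of cells. We always take $L$ large in terms of the fixed parameters.

Two elementary identities will be used. For $L'\asymp L$ and any $N$,
$$\lambda L^2(s_{L'}-s_L)=4\log\frac{L'}L+o(1),\qquad \lambda(T_N-s_LN^2)=\frac{g_N}{g_L}(Y_N+\omega_N)+\lambda N^2(s_N-s_L). \tag{1.4}$$

## 2. Standard facts

### Random walk

A torus is $\mathbb T=\mathbb Z_{N_1}\times\mathbb Z_{N_2}$ with $N_i\ge3$. Its transition matrix is $P$, the restriction of $P$ to $D$ is $P_D$, and $H_x$ is the hitting time of $x$. Let $p_k$ be the heat kernel of $\mathbb Z^2$, and put $G_\lambda(x)=\sum_ke^{-\lambda k}p_k(0,x)$. Write $G^D_\lambda(x,y)$ for the analogous Green function of a torus or subset $D$.

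The following are standard consequences of the local limit theorem and Gaussian estimates [LL]. In (W2)–(W4), the sides of $\mathbb T$ are comparable to $N$.

**(W1)** For $0<\lambda<1$,
$$ce^{-C\sqrt\lambda|x|}\le G_\lambda(x)\le C\log\Big(2+\frac{\lambda^{-1/2}}{1+|x|}\Big).$$
The upper bound is sharp up to a constant for $|x|\le\lambda^{-1/2}$.

**(W2)** We have $\operatorname{tr}P^k\le C(1+N^2/k)$ and
$$\frac{c\,e^{-C\sqrt\lambda N}}{\lambda N^2}\le G_\lambda^{\mathbb T}(x,y)\le\frac C{\lambda N^2}+C\log\Big(2+\frac N{1+|x-y|}\Big).$$
If the sides are even, $k\ge N^2$, and the parities match, then $P^k(x,y)=2|\mathbb T|^{-1}(1+O(e^{-ck/N^2}))$.

**(W3)** We have $\max_{x,y}\mathbb E_yH_x\le h:=|\mathbb T|(\frac2\pi\log N+C)$. Kac's moment bound gives $\mathbb E_ye^{\delta H_x}\le(1-\delta h)^{-1}$ for $0\le\delta<1/h$. Hence
$$\mathbb P_y(H_x>k)\le e(1+k/h)e^{-k/h},\qquad\|P_{\mathbb T\setminus\{x\}}\|\le e^{-1/h},\qquad\mathbb ET_N\le CN^2\log^2N.$$

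**(W4)** If $\mathbb T\setminus D$ contains a connected set of diameter at least $cN$, then $\operatorname{tr}P_D^k\le Ce^{-c'k/N^2}$ for $k\ge N^2$.

### Loop soups

Put $q=e^{-\lambda}/4$. The loop measure $\mu$ gives mass $q^k/k$ to each closed path of length $k\ge2$ and then forgets the root. Let $\mathbb Q_\alpha$ be the law of the Poisson process with intensity $\alpha\mu$. We also write $\mathbb Q_\alpha[\cdot]$ for expectation, and abbreviate $\mathbb Q=\mathbb Q_{1/2}$. The following facts are standard; see [LJ] and [LL, Chapter 9].

**(S1)** The loops in $D$ visiting $x$ have mass $\log G^D_\lambda(x,x)$. Those visiting both $x$ and $y\ne x$ have mass
$$-\log\Big(1-\frac{G_\lambda^D(x,y)^2}{G^D_\lambda(x,x)G^D_\lambda(y,y)}\Big).$$

**(S2)** Let $\nu_o$ be the total number of visits to a vertex $o$, and let $G=G_\lambda^{\mathbb T}(o,o)$. Then
$$\mathbb Q_\alpha(\nu_o=k)=G^{-\alpha}\binom{k+\alpha-1}k(1-1/G)^k.$$
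Given $\nu_o$, the excursions from $o$ form an unordered i.i.d. sample whose law does not depend on $\alpha$. Hence, on the $\sigma$-field of these excursions,
$$d\mathbb Q/d\mathbb Q_1\asymp\sqrt{G/(1+\nu_o)}.$$
Under $\mathbb Q_1$ they are distributed as the completed excursions of a *killed walk* from $o$. This is a walk run for an independent time $\zeta$ with $\mathbb P(\zeta\ge k)=e^{-\lambda k}$.

**(S3)** The loop erasure of a killed walk equals a given self-avoiding path $\eta$ from its starting point with probability
$$(1-e^{-\lambda})q^{|\eta|}\exp\mu(\text{loops meeting }\eta).$$
If the walk is also required to stay in $D\supset\eta$, the same formula holds with loops in $D$. Given its loop erasure $\eta$, the range and duration of the killed walk are distributed as those of $\eta$ together with all loops of a $\mathbb Q_1$-soup that meet $\eta$.

### Normalization

Let $c_\lambda=\frac12\sum_{k\ge1}e^{-\lambda k}p_k(0,0)/k$, and put
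$$\mathsf z=\exp\big(\tfrac12|\mu|-c_\lambda|\mathbb T|\big)=\exp\big(\tfrac12\mu(\text{non-contractible loops})\big).$$
Suppose the aspect ratio is bounded. In $\log\mathsf z$, lengths up to $|\mathbb T|$ contribute $O(1)$, and the others contribute $\frac12\sum_{k>|\mathbb T|}e^{-\lambda k}/k+O(1)$. Thus
$$\mathsf z\asymp1+(\lambda|\mathbb T|)^{-1/2}. \tag{2.1}$$

Let $S$ be the total length of all loops. Define two finite measures and a random variable by
$$\mathbb M=\mathsf z\,\mathbb Q,\qquad\mathbb W=\mathbb W_L=e^{\lambda s_L|\mathbb T|}\,\mathbb M,\qquad\xi=\lambda(S-s_L|\mathbb T|).$$
Under $e^{|\mu|/2}\mathbb Q$, the weight of a configuration depends on $\lambda$ only through the factor $e^{-\lambda S}$. For $L'\asymp L$ and $\lambda'=\lambda_{L'}$ we have $|c_\lambda-c_{\lambda'}|\le C\lambda\ell$. By (1.4), therefore,
$$d\mathbb W_L=\exp\big((\lambda'/\lambda-1)\xi+O(|\mathbb T|/L^2)\big)\,d\mathbb W_{L'}. \tag{2.2}$$

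## 3. Transfer matrices

A *wire configuration* consists of $k_e\ge0$ labelled links on each edge $e$ and, at each vertex, a perfect matching of the incident links. Its weight is $\prod_eq^{k_e}/k_e!$. The matched links form loops.

A one-loop configuration of length $k$ has $2k$ choices of root link and direction. Such a choice amounts to a closed path with a labelling of its steps on each edge. By the exponential formula, the weights multiplied by $e^{-c_\lambda|\mathbb T|}$ therefore induce $\mathbb M$, with orientations forgotten.

The *configuration in a set $D$* consists of the links on edges touching $D$ and the matchings at vertices of $D$. It determines which vertices of $D$ lie on a loop that leaves $D$.

Consider a slab of consecutive columns of height $N_2$, and a bounded function $f\ge0$ of the configuration in it. For $u,v\in\mathbb N_0^{N_2}$, let $\mathsf A_f(u,v)$ be the weighted sum of $f$ over configurations with link numbers $u$ and $v$ on the left and right boundary edges. Each boundary edge contributes the square root of its weight, and each vertex contributes $e^{-c_\lambda}$. For a partition of the torus into slabs,
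$$\mathbb M\Big(\prod_if_i\Big)=\operatorname{tr}\prod_i\mathsf A_{f_i}.$$
Reflecting a slab transposes its matrix. Everything here applies equally to rows.

Let $\mathsf F$ be the matrix of one column with $f=1$. It is symmetric, has nonnegative entries, and $\operatorname{tr}\mathsf F^4<\infty$. So $\mathsf F$ is bounded and $\mathsf F^2$ is Hilbert–Schmidt. A slab of width $j$ satisfies $0\le\mathsf A_f\le\|f\|_\infty\mathsf F^j$ entrywise.

The number of perfect matchings of $d$ objects is $\mathbb E\chi^d$ for a standard Gaussian $\chi$. With independent standard Gaussians $\chi_y$, this gives
$$\mathsf F(u,v)=e^{-c_\lambda N_2}\,\mathbb E\big[\Pi_u\Pi_v\,e^{q\sum_y\chi_y\chi_{y+1}}\big],\qquad\Pi_u=\prod_y(q^{u_y}/u_y!)^{1/2}\chi_y^{u_y}.$$
Thus $\mathsf F$ is positive semidefinite. Finally, $\log\|\mathsf F\|=\lim_{N_1\to\infty}N_1^{-1}\log\mathsf z$, so
$$0\le\log\|\mathsf F\|\le\frac{N_2}2\sum_{j\ne0}\sum_{k\ge1}\frac{p_k(0,(0,jN_2))}k\le\frac{C_0}{N_2}. \tag{3.1}$$

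**Arrangements.** Fix integers $m\ge2$ and $w\ge0$, and put $M=m+2w$. A *tile* is a square of side $M$. Its *cell* is the concentric square of side $m$.

An $n_1\times n_2$ *arrangement* is the family of tiles formed from $n_1$ disjoint arcs of length $M$ in $\mathbb Z_{N_1}$ and $n_2$ such arcs in $\mathbb Z_{N_2}$. Rows and columns meeting no tile are *spare*. An arrangement with margin $w$ can also be viewed as one with margin $0$ and more spare rows and columns. Define
$$\mathcal C=\{\text{for every cell }Q,\text{ each vertex of }Q\text{ lies on a loop not contained in }Q\}.$$
Let $\Xi(n_1,n_2)=\mathbb M(\mathcal C)$ when nothing is spare. For $N=nM+r$, the *standard arrangement* on $\mathbb T_N$ has $n\times n$ tiles, $r$ consecutive spare columns and $r$ consecutive spare rows.

**Lemma 3.1.** Let $n,n_1,n_2$ be even. Put $F(n_1,n_2)=(n_1n_2)^{-1}\log\Xi(n_1,n_2)$ and $F(n)=F(n,n)$.

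(a) $F$ is non-increasing in each variable, and
$$0\le F(n)-F(\infty)\le8n^{-1/3}\big(F(2)-F(4)\big).$$

(b) With $r_1$ spare columns and $r_2$ spare rows,
$$\mathbb M(\mathcal C)\le\exp\Big(\frac{C_0}M\Big(\frac{r_1}{n_2}+\frac{r_2}{n_1}\Big)\Big)\,\Xi(n_1,n_2).$$

(c) Suppose $w\ge1$, $n\ge4$, $r\le n$, $\Xi(2,2)\le1/e$ and $M\ge C_0$. Then the standard arrangement satisfies
$$\log\mathbb M(\mathcal C)\ge(1+2/w)^2\log\Xi(n,n)-C_0/w.$$

*Proof.* Let $\mathsf A$ be the matrix of one column of tiles, with $f$ the indicator of the event for its cells. It is symmetric.

(a) We have $\Xi(n_1,n_2)=\operatorname{tr}|\mathsf A|^{n_1}$. Hence $F$ is non-increasing in $n_1$ and $n_1F$ is convex in $n_1$. The same holds in $n_2$.

Convexity gives $F(\infty,j)\ge2F(2n,j)-F(n,j)$. Using this in both directions, together with monotonicity,
$$F(\infty)\ge2F(2n,\infty)-F(n,\infty)\ge4F(2n)-3F(n).$$
So $d(n)=F(n)-F(\infty)$ satisfies $d(2n)\le\frac34d(n)$. In particular $d(2)\le4(F(2)-F(4))$. Iteration and monotonicity give (a).

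(b) Hölder's inequality for Schatten norms gives
$$\operatorname{tr}(\mathsf A\mathsf F^{a_1}\cdots\mathsf A\mathsf F^{a_{n_1}})\le\|\mathsf F\|^{\sum a_i}\operatorname{tr}\mathsf A^{n_1}.$$
Use this and (3.1) to delete the spare columns, and then the spare rows.

(c) Put $\bar{\mathsf F}=\mathsf F/\|\mathsf F\|$ and $\bar{\mathsf A}=\mathsf A/\|\mathsf F\|^M$. Because of the margins, $\bar{\mathsf A}=\bar{\mathsf F}^w\mathsf B\bar{\mathsf F}^w$ with $\|\mathsf B\|\le1$.

Let $v$ be a unit eigenvector of $\bar{\mathsf A}$ with eigenvalue $\sigma\ne0$. Then $v=\bar{\mathsf F}^wu$ with $\|u\|\le1/|\sigma|$. So $x^{-2w}$ has integral at most $\sigma^{-2}$ against the spectral measure of $\bar{\mathsf F}$ at $v$. Jensen's inequality gives $\langle v,\bar{\mathsf F}^rv\rangle\ge|\sigma|^{r/w}$. Summing over eigenvectors and using (3.1),
$$\operatorname{tr}(\mathsf A^n\mathsf F^r)\ge e^{-C_0/w}\operatorname{tr}|\mathsf A|^{n+r/w}.$$
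By (a), $\operatorname{tr}\mathsf A^2\le\Xi(2,2)^{n/2}\le1$. Convexity of $p\mapsto\log\operatorname{tr}|\mathsf A|^p$ at the points $2$, $n$ and $n+r/w$ now gives
$$\log\operatorname{tr}(\mathsf A^n\mathsf F^r)\ge(1+2/w)\log\operatorname{tr}\mathsf A^n-C_0/w.$$
This inserts the spare columns. Repeat the argument for rows. This time, (a) and (b) give $\operatorname{tr}\mathsf A^2\le e^{C_0n/(2M)}\Xi(2,2)^{n/2}\le1$. ∎

Let $f\ge0$ be a bounded function of the configuration in a rectangle with sides at least $2$, and let $k$ be even. Form a torus from $k\times k$ copies of the rectangle, with neighbouring copies mirror images of each other. Let $\|f\|_k^{k^2}$ be the $\mathbb M$-integral of the product of the corresponding copies of $f$.

**Lemma 3.2 (chessboard estimate).** Partition a torus into a $k\times k$ grid of rectangles, possibly of different sizes, carrying functions $f_{ij}$. Then
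$$\mathbb M\Big(\prod f_{ij}\Big)\le\prod\|f_{ij}\|_k .$$
Moreover, $\|f\|_k\le\|f\|_2$.

*Proof.* Apply $\operatorname{tr}\prod_{i\le k}\mathsf A_i\le\prod_i(\operatorname{tr}(\mathsf A_i\mathsf A_i^*)^{k/2})^{1/k}$ horizontally and then vertically. For the second claim, apply $\operatorname{tr}(\mathsf A\mathsf A^*)^{k/2}\le(\operatorname{tr}\mathsf A\mathsf A^*)^{k/2}$ in both directions. ∎

## 4. An a priori bound

Call a torus *small* if its sides are even and comparable to $L$. On a small torus put $t=s_L|\mathbb T|$. Then $\lambda t\asymp\ell$ and $\mathsf z\asymp\sqrt\ell$.

Let $\tau=4\lfloor L^2\ell^{1/10}\rfloor$. A loop is *long* if its length exceeds $\tau$, and *short* otherwise. Let $J$ be the number of long loops, let $S_1$ be their total length, and put $S_0=S-S_1$.

Put $w_L=\lfloor L\ell^{-30}\rfloor$. A vertex is *deep* if it lies in a cell, at distance at least $w_L$ from the complement of that cell.

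**Lemma 4.1.** On small tori there is a constant $C_1$ with the following property. For $u\ge0$, put
$$k_u=t-(u+C_1)/\lambda,\qquad\mathcal H_u=\{S_1\ge k_u,\ J\le\ell^{1/10}\}.$$
Then
$$\mathbb W(S_1\ge k_u)\le C\sqrt\ell\,e^u,\qquad\mathbb W\big(S_1\ge\max(k_u,t/2)\big)\le Ce^u,\qquad\mathbb W(\xi\ge-u,\ \mathcal H_u^c)\le\ell^{-20}e^u.$$

*Proof.* The numbers of loops of length $j$ are independent Poisson variables with means $a_j=e^{-\lambda j}\operatorname{tr}P^j/(2j)$. For $j>\tau$ we have $\operatorname{tr}P^j=2\cdot1_{\{j\text{ even}\}}+O(e^{-cj/L^2})$. For $k\ge1/\lambda$, the size-bias identity gives
$$k\,\mathbb Q(S_1=k)=\sum_{j>\tau}ja_j\,\mathbb Q(S_1=k-j)\le Ce^{-\lambda k}\,\mathbb Q\big[e^{(\lambda-1/k)S_1}\big].$$
The last expectation is at most $C\exp\sum_{j\text{ even}}(e^{-j/k}-e^{-\lambda j})/j\le C\sqrt{\lambda k}$. Summing, we get for every real $k$
$$\mathbb Q(S_1\ge k)\le Ce^{-\lambda k}(1+\lambda k_+)^{-1/2}. \tag{4.1}$$
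This proves the first two bounds.

Similarly, $\mathbb Q[2^Je^{(\lambda-1/t)S_1}]\le(t/\tau)^C\le\ell^{2C}$. Hence
$$\mathbb Q(S_1\ge k_u,\ J>\ell^{1/10})\le e\,\ell^{2C}\,2^{-\ell^{1/10}}e^{-\lambda k_u}.$$

By (W2), $\mathbb Q[e^{S_0/\tau}]\le\exp(\tau^{-1}\sum_{j\le\tau}\operatorname{tr}P^j)\le e^{C'/(\lambda\tau)}$. Take $C_1=C'+1$. If $\xi\ge-u$ and $S_1<k_u$, then $\lambda S_0>C_1$ and $S_1\ge k_u-S_0$. By independence and (4.1), this has probability at most
$$Ce^{-\lambda k_u}\,\mathbb Q[e^{\lambda S_0};\ \lambda S_0>C_1]\le Ce^{-\lambda k_u}e^{-1/(\lambda\tau)}.$$
Since $1/(\lambda\tau)\asymp\ell^{9/10}$, the third bound follows. ∎

**Lemma 4.2.** Partition a small torus $\mathbb T_{2m}$ into four cells of side $m$. Condition $\mathbb Q$ on the lengths of the long loops, and suppose $J\le\ell^{1/10}$. There is a function $\delta(A)$, tending to $0$ as $A\to\infty$, such that uniformly in these lengths the conditional probability of $\mathcal C$ is at most

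- $\delta(A)+o(1)$, if $S_1\le t-A/\lambda$ with $A$ fixed;
- $C\ell^{-4/5}$, if $S_1\le t/2$.

*Proof.* Root each long loop uniformly. Call its last $\tau$ steps its *closing part*, and the rest its *main part*.

By (W2), the main parts are independent stationary walks, up to total variation error $CJe^{-c\ell^{1/10}}$. With an error of the same order, they can be realized as segments of one stationary walk $X$ within the time interval $[0,S_1]$. To do this, separate consecutive segments by $\tau$ or $\tau-1$ steps, chosen by fair coins to randomize the parity.

Call a vertex *admissible* if it is deep and is at distance at least $w_L$ from all $2J$ endpoints of main parts. We first find an admissible vertex on no main part.

In the first case, put $t'=\lfloor t-A/\lambda\rfloor$. By (1.3) and (1.4), $X[0,t']$ covers the torus with probability at most $\delta(A)+o(1)$. We have $e^{-t'/h}\le\ell^2L^{-2}$. So by (W3), the expected number of unvisited vertices that are not deep is $O(\ell^3w_L/L)$. For each $j\le t'$, reversibility gives
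$$\sum_x\mathbb P(H_x>t',\ |X_j-x|\le w_L)=\frac1{|\mathbb T|}\sum_{|x-y|\le w_L}\mathbb P_y(H_x>j)\,\mathbb P_y(H_x>t'-j)\le\frac{C\ell^4w_L^2}{L^2}.$$
Apply this at the $2J$ endpoint times. With probability $1-o(1)$, every unvisited vertex is then admissible.

In the second case we use [CGPV, Remark 1.2] with $\gamma=0.6$ and $\alpha=0.9$. It concerns a tiling of $\mathbb T_N$ by boxes of side $N^{0.9}$. It states that, with probability at least $1-\exp(-c'N^{0.2})$, a fraction at least $c$ of the boxes are not completely covered at time $0.6\cdot\frac4\pi N^2\log^2N$. Only a fraction $o(1)$ of the boxes contain an inadmissible vertex. So on this event there is an admissible unvisited vertex.

Now condition on the main parts, and fix an admissible vertex $x$ on none of them. For $|y-x|\ge w_L$, (W1) and (W2) give
$$G^{\mathbb T}_{1/\tau}(y,x)\le C\ell^{1/10},\qquad G^{\mathbb T}_{1/\tau}(x,x)\ge c\ell.$$
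Hence $\mathbb P_y(H_x\le\tau)\le C\ell^{-9/10}$. Each half of a closing part, read from its fixed endpoint, has bounded density with respect to a free walk. So the closing parts visit $x$ with probability at most $CJ\ell^{-9/10}$.

By (S1), the short loops that visit $x$ and leave its cell $Q$ have mass at most
$$e\log\big(G_{1/\tau}^{\mathbb T}(x,x)/G^Q_{1/\tau}(x,x)\big)\le C\ell^{-9/10}.$$
If neither a closing part nor such a short loop visits $x$, then $\mathcal C$ fails. ∎

**Proposition 4.3.** Fix $K'\ge1$. Consider an $n\times n$ arrangement with $n$ even and $m/L\in[1/K',K']$, on a torus with sides at most $nm(1+\ell^{-2})$. Then $\mathbb W(\mathcal C)\le e^{Cn^2}$.

*Proof.* View the arrangement as having margin $0$. The excess area contributes $\lambda s_L(|\mathbb T|-n^2m^2)\le Cn^2/\ell$ to the exponent. By Lemma 3.1(a,b), it therefore suffices to treat $\mathbb T_{2m}$ partitioned into four cells.

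By (2.2), $\mathbb W_L\le C(\mathbb W_{m/K'}+\mathbb W_{mK'})$. So we may fix the ratio $b=m/L$. Put $\Phi_m=\max(1,\mathbb W_{m/b}(\mathcal C))$, computed on $\mathbb T_{2m}$.

Let $m'=\lfloor m/2\rfloor$ and $L'=m'/b$, so that $\lambda_{L'}\ge4\lambda$. Each cell contains four cells of side $m'$, and $\mathcal C$ implies the corresponding event for these sixteen cells. Lemma 3.1(a,b) gives $\mathbb W_{L'}(\mathcal C)\le C\Phi_{m'}^4$. By (2.2), for $u\ge0$,
$$\mathbb W_L(\mathcal C,\ \xi<-u)\le Ce^{-3u}\Phi_{m'}^4.$$

On $\{\xi\ge-u\}$ we apply Lemmas 4.1 and 4.2. We split $\mathcal H_u$ according to whether $S_1\ge k_A$, $\ t/2\le S_1<k_A$, or $S_1<t/2$. This gives
$$\Phi_m\le Ce^A+C(\delta(A)+o(1))e^u+Ce^{-3u}\Phi_{m'}^4.$$
Here $C$ does not depend on $A$ or $u$, and the $o(1)$ does not depend on $u$.

Take $e^u=D\Phi_{m'}$. Choose first $D$ and then $A$ large. For all large $m$ we obtain
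$$\Phi_m\le Ce^A+\tfrac12\Phi_{\lfloor m/2\rfloor}.$$
Each $\Phi_m$ is finite, so the sequence is bounded. ∎

## 5. From the walk to the soup

For $N\ge L$, write $V=(N/L)^2$. By (W2) and (2.1), on $\mathbb T_N$,
$$G:=G_\lambda^{\mathbb T_N}(o,o)\le C\ell,\qquad c\sqrt{\ell/V}\le\mathsf z\le C\sqrt\ell. \tag{5.1}$$

**Lemma 5.1.** If some vertex $o$ of an arrangement on $\mathbb T_N$ lies in no cell, then
$$\Psi(L,N)\le e^{C\sqrt V}\,\mathbb W(\mathcal C).$$

*Proof.* Let $\mathcal A\subset\mathcal C$ be the event that the loops through $o$ cover the torus. Let $\sigma$ be the time of the first visit to $o$ after $T_N$. By (S2), the strong Markov property and (W2),
$$p:=\mathbb Q_1(\mathcal A)=\mathbb E_oe^{-\lambda\sigma}\ge\mathbb Ee^{-\lambda T_N}\min_x\frac{G^{\mathbb T_N}_\lambda(x,o)}G\ge e^{-C\sqrt V}\,\mathbb Ee^{-\lambda T_N}.$$
Jensen's inequality and (W3) give $\log(1/p)\le\lambda\mathbb E_o\sigma\le CV^2\ell$. Since $\mathbb Q_1(\nu_o\ge k)\le e^{-k/G}$, it follows that
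$$\mathbb Q_1[\nu_o\mid\mathcal A]\le CG(1+\log(1/p))\le CGV^2\ell.$$
By (S2) and Jensen's inequality, $\mathbb Q(\mathcal A)\ge cp/(V\sqrt\ell)$. Then (5.1) gives $\mathbb M(\mathcal C)\ge cV^{-3/2}p$. ∎

**Standing assumptions.** From here to the end of Section 6, fix $K\ge2$ and let
$$M\in[KL/2,\,2KL],\qquad w=w_L,\qquad m=M-2w,$$
$$N=nM+r,\qquad n\in\{6,12,18,\dots\},\qquad0\le r<n.$$
We use the standard arrangement on $\mathbb T_N$. Note that $V\asymp n^2$. For even $j$ put $\phi_M(j)=F(j)+\lambda s_LM^2$.

Proposition 4.3 gives $\phi_M(2)\le C$. By (1.3) and (1.4), $\Psi(L,4M)\ge e^{-C\bar\omega}$. So Lemma 5.1 gives $\phi_M(4)\ge-C\bar\omega$. Lemma 3.1(a) now yields
$$|\phi_M(n)|\le C\bar\omega,\qquad|\phi_M(n)-\phi_M(\infty)|\le C\bar\omega\,n^{-1/3}. \tag{5.2}$$
Since $\lambda s_LM^2\asymp\ell$, we have $\Xi(2,2)\le1/e$ and $|\log\Xi(n,n)|\le Cn^2\ell$. Lemma 3.1(b,c) then gives
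$$|\log\mathbb M(\mathcal C)-\log\Xi(n,n)|+|\log\mathbb W(\mathcal C)-n^2\phi_M(n)|\le Cn^2\ell/w. \tag{5.3}$$

## 6. From the soup to the walk

This section proves the reverse comparison. It is essential that the coefficient of $n^2$ below does not depend on $K$.

**Proposition 6.1.** $\Psi(L,N)\ge e^{-C_0n^2-Cn}\,\mathbb W(\mathcal C)$.

### The cost of covering a set

For $U\subset\mathbb T_N$, let $T(U)$ be its cover time and put
$$\operatorname{Cost}(U)=-\log\min_y\mathbb E_ye^{-\lambda T(U)}.$$
This is increasing in $U$. For nonempty $U$ of diameter at most $2M$, put
$$\rho(U)=\min_{x,y\in U}\frac{G_\lambda(x-y)}{G_\lambda(0)},\qquad\Gamma(U)=\log\ell+\frac{1+\log|U|}{\rho(U)},$$
where $x-y$ is the shortest displacement. Put $\Gamma(\varnothing)=0$. With $\epsilon=(\log\ell)/\ell$, (W1) gives
$$\rho(U)\ge c\epsilon,\qquad\Gamma(U)\le\ell^2. \tag{6.1}$$

**Lemma 6.2.** If $U_1,\dots,U_j$ have diameter at most $2M$, then
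$$\operatorname{Cost}\Big(\bigcup_iU_i\Big)\le C\sum_i\Gamma(U_i)+CN\sqrt{\lambda j}.$$

*Proof.* Lifting to the plane gives $\mathbb E_xe^{-\lambda H_y}\ge G_\lambda(x-y)/G_\lambda(0)$.

First start the walk in a single set $U$, and order $U$ uniformly at random. Let $\sigma_i$ be the cover time of the first $i$ points, with $\sigma_0=0$. Let $A_i$ be the event that the $i$th point is the last of these to be visited. By symmetry and the strong Markov property,
$$\tfrac1i\,\mathbb Ee^{-\lambda\sigma_i}=\mathbb E[e^{-\lambda\sigma_i};A_i]\ge\rho(U)\,\mathbb E[e^{-\lambda\sigma_{i-1}};A_i].$$
Off $A_i$ we have $\sigma_i=\sigma_{i-1}$. Hence $\mathbb Ee^{-\lambda\sigma_{i-1}}\le(1+\frac1{i\rho(U)})\,\mathbb Ee^{-\lambda\sigma_i}$, and so
$$\mathbb Ee^{-\lambda T(U)}\ge e^{-(1+\log|U|)/\rho(U)}.$$

Any $j$ points of the torus can be visited in an order of total length $O(N\sqrt j)$. Cover the nonempty $U_i$ in such an order. By (W1), travelling a distance $d$ to the next set costs at most $C\log\ell+C\sqrt\lambda\,d$. Since $\sqrt\lambda M\le1$, the diameters of the sets add only a constant per nonempty set. ∎

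### Small loops are rarely needed

Partition $\mathbb T_N$ into $n\times n$ *boxes* by attaching the spare columns and rows to the last column and row of tiles. A *block* is a $3\times3$ array of boxes. It is *regular* if it contains at most $w$ spare columns and at most $w$ spare rows.

For a block $R$, let $\mathcal C_R$ be the part of $\mathcal C$ that concerns its nine cells. Let $U_R$ be the set of vertices of its central box that lie on no loop leaving $R$. Both are determined by the configuration in $R$.

**Lemma 6.3.** For a regular block $R$,
$$\|1_{\mathcal C_R}\Gamma(U_R)\|_2\le\ell^{-1/2}e^{-9\lambda s_LM^2}.$$

*Proof.* Work on the small torus formed from four reflected copies $R_1,\dots,R_4$ of $R$. Write $U_i=U_{R_i}$ and $\Pi=\prod_i\Gamma(U_i)$, so that $\Pi\le\ell^8$. The area is at least $36M^2$, so it suffices to show that $\mathbb W(1_{\mathcal C}\Pi)\le\ell^{-2}$.

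Take $u=\log\ell$. By (2.2) and Proposition 4.3 at scale $L'=L/4$, we have $\mathbb W(\mathcal C,\ \xi<-u)\le C\ell^{-15}$. Together with Lemma 4.1, this gives
$$\mathbb W(\mathcal C\setminus\mathcal H_u)\le C\ell^{-15},\qquad\mathbb W(S_1\ge k_u)\le C\ell. \tag{6.2}$$

A loop of given length $k>\tau$ avoids $x$ with probability $\operatorname{tr}P^k_{\mathbb T\setminus\{x\}}/\operatorname{tr}P^k$. Both spectra are symmetric about $0$. Eigenvalue interlacing and (W3) bound the numerator by $2e^{-k/h}+\operatorname{tr}P^k-2$. So the ratio is at most $e^{-k/h}(1+e^{-c\ell^{1/10}})$.

Consequently, given lengths in $\mathcal H_u$, a fixed vertex lies on no long loop with probability at most $2e^{-k_u/h}\le\ell^3L^{-2}$. By Markov's inequality and (W4), all of the following then hold with conditional probability at least $1-C\ell^{-27}$:

- no long loop is contained in one $R_i$;
- at most $\ell^{30}$ vertices lie on no long loop;
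- all those vertices are deep.

Call a loop *outer* if it is contained in no $R_i$. Let $\mathcal G$ be the event that the long outer loops have total length at least $k_u$, and that each $U_i$ consists of at most $\ell^{30}$ vertices, all deep. The event $\mathcal G$ and the sets $U_i$ depend only on the outer loops. By (6.2) and the preceding paragraph,
$$\mathbb W(\mathcal C\setminus\mathcal G)\le C\ell^{-15},\qquad\mathbb W(\mathcal G)\le C\ell. \tag{6.3}$$

Condition on outer loops satisfying $\mathcal G$. Let $Q_i$ be the central cell of $R_i$. On $\mathcal C$, the set $U_i$ must be covered by loops that are contained in $R_i$ and leave $Q_i$. These four requirements are independent. We claim that the $i$th has probability at most $C\epsilon\rho(U_i)$ when $U_i\ne\varnothing$.

Loops in $R_i$ are loops of $\mathbb Z^2$. For deep $x,y\in Q_i$, (W1) gives
$$0\le G_\lambda(x-y)-G^{Q_i}_\lambda(x,y)\le C\log\ell.$$
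By (S1), the planar loops that visit $x$ and leave $Q_i$ have mass at most $C\epsilon$. This proves the claim if $\rho:=\rho(U_i)>1/2$.

Otherwise, choose $x,y\in U_i$ attaining $\rho$. By (S1), the planar loops that visit both points and leave $Q_i$ have mass at most
$$\log\frac{1-(\rho-C\epsilon)_+^2}{1-\rho^2}\le C\epsilon\rho.$$
Two different loops visit $x$ and $y$ with probability at most $C\epsilon^2$, which is at most $C\epsilon\rho$ by (6.1). This proves the claim.

On $\mathcal G$ we have $\Gamma(U_i)\le C(\log\ell)/\rho(U_i)$ for nonempty $U_i$, and $\Pi=0$ if some $U_i$ is empty. By (6.3),
$$\mathbb W(1_{\mathcal C}\Pi)\le C\ell^{-7}+C\ell\,(\epsilon\log\ell)^4\le\ell^{-2}.\qquad∎$$

Call a loop on $\mathbb T_N$ *big* if it has two vertices at sup-distance at least $M$. Let $U$ be the set of vertices on no big loop.

**Lemma 6.4.** $\mathbb Q[\operatorname{Cost}(U)\mid\mathcal C]=o(n^2)$ as $L\to\infty$, uniformly in $M$, $n$ and $r$.

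*Proof.* Let $k=n/3$, and take one of the nine partitions of the torus into $k\times k$ blocks. The torus that defines $\|1_{\mathcal C_R}\|_k$ has $n\times n$ tiles and at most $kr$ spare rows and columns. So Lemma 3.1(b) gives, for every block $R$,
$$\|1_{\mathcal C_R}\|_k\le B:=\big(e^{C_0n/M}\,\Xi(n,n)\big)^{1/k^2}.$$
By (5.2), $B\ge e^{-C\bar\omega}e^{-9\lambda s_LM^2}$, and $e^{C\bar\omega}=\ell^{o(1)}$. Lemmas 3.2 and 6.3 therefore give $\|1_{\mathcal C_R}\Gamma(U_R)\|_k\le\ell^{-1/3}B$ for regular $R$.

Expanding the product and applying Lemma 3.2,
$$\mathbb M\Big(1_{\mathcal C}\prod_{R\text{ regular}}\big(1+\ell^{-2}\Gamma(U_R)\big)\Big)\le B^{k^2}(1+\ell^{-7/3})^{k^2}.$$
Divide by $\mathbb M(\mathcal C)$ and take logarithms. Use (5.3), Jensen's inequality, and $\log(1+x)\ge x/2$ on $[0,1]$. This yields
$$\mathbb Q\Big[\sum_{R\text{ regular}}\Gamma(U_R)\ \Big|\ \mathcal C\Big]\le Cn^2\ell^{-1/3}.$$

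Every box is the central box of a block $R$ in one of the nine partitions, and its intersection with $U$ is contained in $U_R$.

Irregular blocks exist only if $n>r>w$. In that case their central boxes can be covered by $Cn(1+r/M)\le Cn^2/w$ squares of side $M$. Each such square has $\Gamma\le\ell^2$.

Now apply Lemma 6.2 with $j\le Cn^2$, noting that $Nn\sqrt\lambda\le Cn^2/\sqrt\ell$. ∎

### Proof of Proposition 6.1

**Step 1: passing to intensity one.** Let
$$\mathcal E=\mathcal C\cap\{\operatorname{Cost}(U)\le n^2\}\cap\{S\ge s_LN^2/2\}.$$
By (2.2) and Proposition 4.3 at scale $L/2$, we have $\mathbb W(\mathcal C,\ S<s_LN^2/2)\le e^{-cn^2\ell}$. By (5.2) and (5.3), this is negligible compared with $\mathbb W(\mathcal C)$. Together with Lemma 6.4, this gives
$$\mathbb Q(\mathcal E)\ge\tfrac12\mathbb Q(\mathcal C)\ge e^{-CV\ell}.$$

Since $S=\sum_o\nu_o$, some vertex $o$ has $\mathbb Q[\nu_o\mid\mathcal E]\ge c\ell^2$. The tail bound $\mathbb Q(\nu_o\ge k)\le e^{-k/G}$ and (5.1) give $\mathbb Q[\nu_o^2\mid\mathcal E]\le CV^2\ell^4$. By Hölder's inequality,
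$$\mathbb Q[\sqrt{\nu_o}\mid\mathcal E]\ge\frac{\mathbb Q[\nu_o\mid\mathcal E]^{3/2}}{\mathbb Q[\nu_o^2\mid\mathcal E]^{1/2}}\ge\frac{c\ell}V.$$

Let $\mathcal E_o\supset\mathcal E$ be the event that the set of vertices lying neither on a big loop nor on a loop through $o$ has cost at most $n^2$. This event is increasing. It depends on the loops through $o$ only through their excursions.

Raise the intensity of the loops through $o$ using (S2), and that of the other loops by monotonicity. With (5.1), we obtain
$$\mathbb Q_1(\mathcal E_o)\ge cG^{-1/2}\,\mathbb Q[\sqrt{\nu_o};\ \mathcal E]\ge cV^{-1}\,\mathbb M(\mathcal C). \tag{6.4}$$
Also $\mathbb Q_1(\mathcal E_o)\ge\mathbb Q(\mathcal E)\ge e^{-CV\ell}$.

**Step 2: a dense loop erasure.** Let $j=\lceil100N/M\rceil\le C_0n$ and $d=N/j$. Let $D$ be the projection to $\mathbb T_N$ of
$$\{(x,y)\in\mathbb Z^2:\ -d\le x\le jN-3d,\ \ |y-x/j|\le d/4\}.$$
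This is a helical tube whose turns are at vertical distance $d\le M/100$. It does not touch itself, so it contains no non-contractible loop.

Consider the event that a killed walk from $0$ stays in $D$ and dies at a point with $x\ge jN-5d$. Chain $O(j^2)$ displacements of size $d$, and recall that $\lambda d^2\le1$. This shows that the event has probability at least $e^{-C_0j^2}\lambda d^2$.

Call the loop erasures of such paths, and their translates, *horizontal helices*. Define vertical helices by exchanging the coordinates.

A horizontal helix crosses every rectangle of width $M/2$ and height $M/10$ lengthwise. Indeed, several turns of the tube pass through such a rectangle, and at most one of them is affected by the ends of the tube.

Let $\eta$ be a horizontal helix from $0$. The non-contractible loops avoiding $\eta$ have mass at most $C_0$. For lengths above $N^2$ this follows from (W4), and for shorter lengths from the Gaussian bound. By (S3), dropping the requirement that the walk stay in $D$ therefore multiplies the probability of the loop erasure $\eta$ by at least
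$$e^{-C_0}\mathsf z^2\ge(C_0\lambda N^2)^{-1}.$$
Summing over $\eta$ gives
$$\mathbb P(\text{the loop erasure of a killed walk is a horizontal helix})\ge e^{-C_0n^2}. \tag{6.5}$$

**Step 3: attaching the loops.** Run the walk from $o$ for two consecutive independent killing times $\zeta_1,\zeta_2$. Let $\eta_1,\eta_2$ be the loop erasures of the two pieces. By (6.5), with probability at least $e^{-C_0n^2}$, $\eta_1$ is a horizontal helix and $\eta_2$ is a vertical one. Condition on such a pair.

Around any vertex, four rectangle crossings form a circuit inside the square of side $M/2$ centred at that vertex. Hence every big loop meets $\eta_1\cup\eta_2$. So does every loop through $o$.

Let $\mathcal L,\mathcal L'$ be independent $\mathbb Q_1$-soups. By (S3), we can realize the ranges and durations of the two pieces as follows.

- The first piece consists of $\eta_1$ and the loops of $\mathcal L$ meeting $\eta_1$.
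- The second consists of $\eta_2$, the loops of $\mathcal L$ meeting $\eta_2$ but not $\eta_1$, and the loops of $\mathcal L'$ meeting both.

Let $T'$ be the first time at which the unvisited set has cost at most $n^2$. If $\mathcal L\in\mathcal E_o$, then $T'\le\zeta_1+\zeta_2$.

It remains to bound $\zeta_2$. Let $S''$ be the total length of the loops of $\mathcal L$ avoiding $\eta_1$. For $\delta=c/N^2$ with $c$ small, (W2) and (W4) give
$$\log\mathbb Q_1\big[e^{\delta S''}\big]=\sum_ke^{-\lambda k}\,\frac{e^{\delta k}-1}k\operatorname{tr}P^k_{\mathbb T_N\setminus\eta_1}\le2\delta N^2G+C\le C\ell.$$
So $S''\le CV\ell N^2$ except with probability $\frac12\mathbb Q_1(\mathcal E_o)$. The total length of $\mathcal L'$ has mean at most $N^2G$, and $|\eta_2|\le N^2$. Thus, with $t_1=C'V\ell N^2$,
$$\mathbb P(T'\le\zeta_1+\zeta_2,\ \zeta_2\le t_1)\ge\tfrac14e^{-C_0n^2}\,\mathbb Q_1(\mathcal E_o).$$
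The left side equals
$$\sum_{0\le i\le t_1}(1-e^{-\lambda})e^{-\lambda i}\,\mathbb E_oe^{-\lambda(T'-i)_+}\le\lambda(t_1+1)\,\mathbb E_oe^{-\lambda T'}\le CV^2\,\mathbb E_oe^{-\lambda T'}.$$
The strong Markov property at $T'$ gives $\mathbb Ee^{-\lambda T_N}\ge e^{-n^2}\mathbb E_oe^{-\lambda T'}$. Combining these bounds with (6.4),
$$\mathbb Ee^{-\lambda T_N}\ge cV^{-3}e^{-C_0n^2}\,\mathbb M(\mathcal C).$$
Since $V\le Cn^2$, the proposition follows. ∎

## 7. Proofs of the main results

**Proof of Theorem 4.** Under the standing assumptions, Lemma 5.1, Proposition 6.1 and (5.3) give
$$|\log\Psi(L,N)-n^2\phi_M(n)|\le C_0n^2+Cn.$$
Put $\beta_M=(L/M)^2\phi_M(\infty)$. We have $N/(nM)=1+O(1/M)$ and $M\ge KL/2$. So (5.2) gives $|\beta_M|\le C\bar\omega$ and
$$|\psi(L,N)-\beta_M|\le C_0K^{-2}+C\bar\omega\,n^{-1/3}. \tag{7.1}$$

Let $M,M'\in[KL/2,2KL]$ be integers. Keep $L$ fixed, and let $N\to\infty$ through multiples of $6MM'$. Then (7.1) shows that $|\beta_M-\beta_{M'}|\le2C_0K^{-2}$.

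Finally, every $N\ge12KL$ satisfies the standing assumptions with $n=6\lfloor N/(6KL)\rfloor$ and $M=\lfloor N/n\rfloor$. Apply (7.1) to $N$ and to $N'$. ∎

**Proof of Theorem 1.** Take $\omega\equiv0$. The bound on $\psi$ in Theorem 4 and (1.4) show that $\limsup_N\mathbb Ee^{-\theta Y_N}<\infty$ for every $\theta>0$. By (1.2), (1.4) and uniform integrability, for each fixed $b$,
$$\lim_{L\to\infty}\psi(L,\lceil bL\rceil)=b^{-2}\log\mathbb Ee^{-b^2Y}-4\log b.$$
By Theorem 4, the right side is Cauchy as $b\to\infty$. Call its limit $\beta\in\mathbb R$. Applying Theorem 4 again,
$$\psi(L,N)\to\beta\qquad\text{whenever }L\to\infty\text{ and }N/L\to\infty. \tag{7.2}$$

Given $s\to\infty$, choose $L$ with $s_L=s$. Then $\sqrt{\pi s}=2\ell-\frac12\log\ell+o(1)$. Hence $V=(N/L)^2\sim V(N,s)\to\infty$.

Put $X=\lambda(sN^2-T_N)/V$. For fixed $\theta>0$, choose $L'$ with $\lambda_{L'}=\theta\lambda$, so that $L/L'\to\sqrt\theta$. By (7.2) and (1.4) at scale $L'$,
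$$V^{-1}\log\mathbb Ee^{\theta VX}\to\Lambda(\theta):=\theta(\beta+2\log\theta).$$
The function $\Lambda$ is smooth and strictly convex. Its minimum is attained at $\theta_*=e^{-1-\beta/2}$ and equals $-c_*$, where
$$c_*=2e^{-1-\beta/2}.$$
Chernoff's bound gives $\limsup V^{-1}\log\mathbb P(X\ge0)\le-c_*$.

For the lower bound, take $\theta>\theta_*$ and tilt the law by $e^{\theta VX}$. Since $\Lambda$ is differentiable, $X\to\Lambda'(\theta)>0$ in probability under the tilted law. Hence
$$\liminf V^{-1}\log\mathbb P(X\ge0)\ge\Lambda(\theta)-\theta\Lambda'(\theta).$$
Now let $\theta\downarrow\theta_*$. ∎

**Proof of Corollary 2.** Fix $x$, and let $N=\lceil e^{x/4}L\rceil$. By (1.2) and (1.4),
$$\mathbb P(T_N\le s_LN^2)\to\mathbb P(Y\le-x)>0\qquad\text{as }L\to\infty.$$
Theorem 1 along a diagonal sequence gives the first claim.

By (1.2), that claim reads $-\log\mathbb Ee^{-uZ}\sim c_*\sqrt{u/\kappa}$ as $u\to\infty$. De Bruijn's Tauberian theorem [BGT, Theorem 4.12.9] states that $-\log\mathbb Ee^{-uZ}\sim2\sqrt{Bu}$ is equivalent to $-\log\mathbb P(Z\le\varepsilon)\sim B/\varepsilon$. The second claim follows. ∎

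**Proof of Theorem 3.** Take $\omega_x=(\log\log x)^a$, so that (1.3) follows from Abe's theorem. Choose $L$ with $s_L=s:=\frac4\pi\gamma\log^2N$. Then
$$(N/L)^2=N^{2(1-\sqrt\gamma)}(\log N)^{-1/2+o(1)}.$$
Fix $\delta>0$. Put $L_\pm=L\ell^{\pm\delta}$ and $V_\pm=(N/L_\pm)^2$. Then
$$\lambda_{L_\pm}N^2(s_{L_\pm}-s)=\pm(4\delta+o(1))V_\pm\log\ell,$$
whereas $\bar\omega=o(\log\ell)$. Chernoff's bound and Theorem 4 at scale $L_+$ give $\mathbb P(T_N\le sN^2)\le e^{-V_+}$.

For the lower bound, put $X=\lambda_{L_-}(T_N-s_{L_-}N^2)$. Theorem 4 and (1.4) give
$$\mathbb Ee^{-X}\ge e^{-C\bar\omega V_-},\qquad\mathbb Ee^{-2X}\le e^{C\bar\omega V_-}.$$
By the Paley–Zygmund inequality, $X\le C'\bar\omega V_-$ with probability at least $e^{-C'\bar\omega V_-}$. On this event $T_N\le sN^2$. Since $\delta>0$ is arbitrary, the theorem follows. ∎
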